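\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\du}{\,\mathrm{d}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Toroidal geons and rings of light around a black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth static asymptotically flat solutions of the massless Einstein--Vlasov system are constructed in which the radiation fills a thin solid torus. This establishes the existence of Wheeler's toroidal geon in the kinetic description of light. When the thickness $\eps$ tends to $0$, the lapse on the torus tends to $1/e$ and the mass decays like $1/\log\frac1\eps$. Any finite number of such rings can also be placed around a black hole, at arbitrary radii outside the photon sphere and with arbitrarily small total mass, which is impossible in spherical symmetry. The construction rests on the logarithmic scaling that desingularizes vortex rings.
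\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Statement of the problem}
In the kinetic description of light, a space-time metric $g$ and a photon density $f\ge0$ on the bundle of future null cones obey the \emph{massless Einstein--Vlasov system}
\begin{equation}\label{EV}
\left\{
\begin{aligned}
&\Ric(g)=8\pi T,\qquad T=\int \mathbf p\otimes\mathbf p\, f\,\frac{\mathrm d^3p}{|p|},\\
&f\text{ is constant along null geodesics}.
\end{aligned}
\right.
\end{equation}
The integral is computed in an orthonormal frame, where $\mathbf p=(|p|,p)$. The tensor $T$ is trace-free. Small regular data disperse \cite{Ta}, and since the particles are massless there is no Newtonian limit from which equilibria could be obtained.

In 1931, Tolman, Ehrenfest and Podolsky found that antiparallel beams of light attract each other \cite{TEP}. In 1955, Wheeler proposed that radiation could be confined by its own gravity, and called such an object a \emph{geon} \cite{Wh}. His basic example was the \emph{toroidal geon}, in which two equal streams of light run in opposite directions around a ring. Because the axisymmetric equations were too difficult, he turned to a spherically symmetric model. Ernst then studied straight beams and gave an approximate treatment of the torus \cite{Er}.

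The rigorous theory came much later. Andr\'easson, Fajman and Thaller modelled geons by static solutions of \eqref{EV} and proved that spherical shells of photons exist \cite{AFT}. Andr\'easson surrounded a Schwarzschild black hole by any number of well separated shells \cite{An}. Shells with a cosmological constant are studied in \cite{Lambda}. Beyond spherical symmetry, solutions with \emph{massive} particles were obtained near spherical Newtonian states by Andr\'easson, Kunze and Rein \cite{AKR1,AKR2} and near Kerr space-times by Jabiri \cite{Ja}, and thin massive tori were computed numerically in \cite{AAL}. The survey of Ames and Andr\'easson \cite{AA} opens with Wheeler's toroidal geon, and lists massless particles and matter coupled to a black hole among the open directions. To our knowledge, all the asymptotically flat steady states of \eqref{EV} with compactly supported matter constructed so far are spherically symmetric.

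\subsection{Geons in empty space}
We consider static axisymmetric metrics
\begin{equation}\label{metric}
g=-e^{2\nu}\mathrm dt^2+W^2e^{-2\nu}\mathrm d\theta^2+e^{2\zeta-2\nu}(\mathrm dr^2+\mathrm dz^2),
\end{equation}
where $W,\nu,\zeta$ are functions of $x=(r,z)\in\R^2_+=(0,\infty)\times\R$. The energy $E=-g(\partial_t,\mathbf p)$ and the angular momentum $L=g(\partial_\theta,\mathbf p)$ are constant along geodesics.

Fix a nonzero spectrum $F\in C_c^\infty((0,\infty))$ with $F\ge 0$, and a profile $G\in C^\infty(\R)$ with $G=0$ on $(-\infty,0]$ and $G>0$ on $(0,\infty)$. A \emph{ring of light} is a density which is given over an axisymmetric solid torus by
\begin{equation}\label{ansatz}
f=A\,F(E)\,G\Bigl(\frac1w\log\frac{|L|}{bE}\Bigr),\qquad A,b,w>0,
\end{equation}
and which vanishes near the boundary of this torus and outside it. It is constant along geodesics and, being even in $L$, it consists of two equal opposite streams. We say that a family of rings is \emph{$\eps$-thin at $x_*$} if the meridian section of $\{T\ne0\}$ is $x_*+\eps\omega_\eps$, where $\omega_\eps$ is a smooth bounded domain whose boundary converges in $C^1$ to the unit circle as $\eps\to0$.

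\begin{theorem}\label{thmGeon}
For every $R>0$ and every small $\eps>0$, the system \eqref{EV} has a smooth, static, geodesically complete and asymptotically flat solution of the form \eqref{metric} on $\R\times\R^3$ whose matter is a ring of light, $\eps$-thin at $(R,0)$. As $\eps\to0$, one has uniformly on the ring
\[
e^{\nu}\to\frac1e,\qquad We^{-\nu}\to eR,\qquad \zeta=O(1),
\]
and the ADM mass $M_\eps$ satisfies
\[
\lim_{\eps\to0}M_\eps\log\tfrac1\eps=\pi R.
\]
\end{theorem}

Thus the redshift of the ring tends to $e-1$ whatever $F$ and $G$ are, and the ratio of its mass to its circumference $2\pi We^{-\nu}$ tends to $0$. The theorem concerns the kinetic model \eqref{EV}. We do not construct solutions of the Einstein--Maxwell equations, and we do not address uniqueness or stability.

\subsection{Rings of light around a black hole}
The Schwarzschild metric of mass $m\ge0$ has the form \eqref{metric} with $W=r$,
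\[
\nu=\nu_S=\frac12\log\frac{\ell-m}{\ell+m},\qquad \ell=\frac{|x-(0,m)|+|x+(0,m)|}2,
\]
and $\zeta=\gamma_S$ an explicit function. Its horizon is the segment $\Sigma=\{0\}\times[-m,m]$. The equatorial circle of area radius $R$ is the point $(\sqrt{R(R-2m)},0)$, at which
\begin{equation}\label{schw}
e^{2\nu_S}=1-\frac{2m}R,\qquad r\,\partial_r\nu_S=\frac m{R-m}.
\end{equation}
Test photons have circular orbits only at $R=3m$. A thin self-gravitating ring can orbit at any larger radius, however small its mass.

\begin{theorem}\label{thmHole}
Let $m\ge0$ and $3m<R_1<\dots<R_N$, and set
\[
r_j=\sqrt{R_j(R_j-2m)},\qquad x_j=(r_j,0),\qquad V_j^*=\frac{R_j-3m}{R_j-m}.
\]
For every small $\eps>0$, the system \eqref{EV} has a smooth, static, asymptotically flat solution of the form \eqref{metric} whose matter is the sum of $N$ rings of light, $\eps$-thin at $x_1,\dots,x_N$. If $m=0$, it is defined on $\R\times\R^3$. If $m>0$, it is defined outside a segment of the axis and extends smoothly through a nondegenerate horizon, whose area tends to $16\pi m^2$.

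As $\eps\to0$, $(W,\nu,\zeta)\to(r,\nu_S,\gamma_S)$ in $C^\infty_{\mathrm{loc}}(\R^2_+\setminus\{x_1,\dots,x_N\})$. Uniformly on the $j$-th ring,
\[
e^\nu\to\sqrt{1-\frac{2m}{R_j}}\;e^{-V_j^*},\qquad We^{-\nu}\to R_je^{V_j^*},\qquad\zeta=O(1),
\]
and the ADM mass satisfies
\[
\lim_{\eps\to0}\,(M_\eps-m)\log\tfrac1\eps=\pi\sum_{j=1}^Nr_jV_j^*.
\]
\end{theorem}

In contrast, a spherical shell of light with inner radius $R_1$ always satisfies $M-m\ge(R_1-3m)/4$ (proposition~\ref{propSphere}).

The guiding idea is taken from the work of de Valeriola and Van Schaftingen on vortex rings \cite{dVVS}, which builds on \cite{SVS}. They study
\[
-\dive\Bigl(\frac{\nabla u}{\beta}\Bigr)=\frac{\beta}{\eps^2}\bigl(u-q\log\tfrac1\eps\bigr)_+^p .
\]
Because the threshold is $\log\frac1\eps$ times larger than the oscillation of $u$ in the core, the core is located at leading order by the function $q^2/\beta$.

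Here is the formal counterpart for light. If $W\simeq r$, the density \eqref{ansatz} is supported where $\nu_S-\nu>q:=\nu_S+\frac12\log(b/r)$. For a line density of order $1/\log\frac1\eps$, the function $(\nu_S-\nu)\log\frac1\eps$ solves a problem of the above type with $\beta=1/r$. The condition $\partial_r(rq^2)=0$ reads $q=1-2r\partial_r\nu_S$, which by \eqref{schw} is the depth $V_j^*$. The logarithmic scaling therefore produces a potential well of finite depth from a vanishing mass, and this replaces the missing Newtonian limit.

The critical point of $rq^2$ is not a minimum, and $\nu$ is coupled to $W$ and $\zeta$, so the least energy solutions of \cite{dVVS} are not available. We use instead a reduction of Lyapunov--Schmidt type, in which the depth of each well is adjusted to cancel the radial force on the ring. As in \cite{AKR1,AKR2}, the Einstein equations left out of the reduced system are recovered from the Bianchi identity.

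Section~\ref{secConstruction} builds the fields generated by prescribed cores. Section~\ref{secAsymptotics} computes their behaviour in the cores and the force. Section~\ref{secGeons} selects the cores by a fixed point argument and proves the theorems.

\section{Construction of the fields}\label{secConstruction}

\subsection{Preliminaries}
The operators $\nabla$, $\dive$ and $\Delta$ are those of the Euclidean $(r,z)$-plane. We write $\partial=\partial_r-i\partial_z$ and $\bar\partial=\partial_r+i\partial_z$, so that $\bar\partial\partial=\Delta$. For $\kappa\ge0$, let
\[
h_\kappa(u)=\int_0^\infty G(u-s)e^{-2\kappa s}\du s,\qquad h=h_0 .
\]
These functions are smooth, vanish for $u\le0$, are positive for $u>0$, and satisfy
\begin{equation}\label{hk}
h_\kappa'=G-2\kappa h_\kappa,\qquad 0\le h_\kappa(u)-h_{3\kappa}(u)\le4\kappa u_+h_\kappa(u).
\end{equation}

Let $c$ be the cosine of the angle between $p$ and $\partial_\theta$ in the static frame, so that $E=e^\nu|p|$ and $L=We^{-\nu}|p|c$. The density \eqref{ansatz} with $w=2\kappa$ is then $AF(E)G(u+\frac1{2\kappa}\log|c|)$, where
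\begin{equation}\label{uDef}
2\kappa u=\log(We^{-2\nu})-\log b .
\end{equation}
Its tensor $T$ is diagonal in the static frame, with energy density $\varrho$, pressure $\varpi$ in the directions $r$ and $z$, and pressure $\varrho-2\varpi$ in the direction $\theta$. Set $S=8\pi We^{2\zeta-2\nu}\varrho$ and $P=16\pi We^{2\zeta-2\nu}\varpi$. The substitution $|c|=e^{-2\kappa s}$ gives
\begin{equation}\label{SP}
S=aWe^{2\zeta-6\nu}h_\kappa(u),\qquad P=aWe^{2\zeta-6\nu}(h_\kappa-h_{3\kappa})(u),
\end{equation}
with $a=64\pi^2\kappa A\int_0^\infty F(E)E^3\du E$.

The nonzero components of the Ricci tensor of \eqref{metric} are determined by
\begin{gather*}
We^{2\zeta-2\nu}R^t_t=-\dive(W\nabla\nu),\qquad We^{2\zeta-2\nu}(R^t_t+R^\theta_\theta)=-\Delta W,\\
W(R_{rr}+R_{zz})=-2W(\Delta\zeta+|\nabla\nu|^2)+2\dive(W\nabla\nu)-\Delta W,\\
W\Bigl(\frac{R_{rr}-R_{zz}}2-iR_{rz}\Bigr)=\Phi:=\partial W\,\partial\zeta-W(\partial\nu)^2-\tfrac12\partial^2W .
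\end{gather*}
Hence the Einstein equations are equivalent to $\Phi=0$ together with
\begin{equation}\label{P}\tag{$\mathcal P$}
\Delta W=P,\qquad\dive(W\nabla\nu)=S,\qquad\Delta\zeta=\frac{S-P}W-|\nabla\nu|^2 .
\end{equation}
The Bianchi identity takes the following form, in which \eqref{uDef} is not assumed.

\begin{lemma}\label{lemBianchi}
If smooth functions $W>0$, $\nu$, $\zeta$ and $u$ satisfy \eqref{P} and \eqref{SP} for some constant $a$, then
\[
\bar\partial\Phi=\bigl(S-\tfrac32P\bigr)\,\partial(\log W-2\nu-2\kappa u).
\]
\end{lemma}

\begin{proof}
Since $2\,\partial\nu\,(\nabla W\cdot\nabla\nu)=\partial W|\nabla\nu|^2+\bar\partial W(\partial\nu)^2$, the equations \eqref{P} give
\[
\bar\partial\Phi=P\,\partial\zeta+(S-P)\,\partial\log W-2S\,\partial\nu-\tfrac12\partial P .
\]
By \eqref{hk} and \eqref{SP}, $\frac12\partial P=P\,\partial(\frac12\log W+\zeta-3\nu)+\kappa(2S-3P)\,\partial u$.
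\end{proof}

In vacuum we rely on Weyl's classical theory \cite{We}, in the following form. Suppose that $\Delta W=0$, $\dive(W\nabla\nu)=0$ and $\nabla W\ne0$. Locally there is a function $Z$ such that $W+iZ$ is holomorphic in $r+iz$, and $\nu$ is an axisymmetric harmonic function on $\R^3$ in the cylindrical coordinates $(W,\theta,Z)$. The relation
\begin{equation}\label{gamma}
\partial\gamma=\frac{W(\partial\nu)^2}{\partial W}
\end{equation}
defines a closed real one-form $\mathrm d\gamma$, and $\zeta=\gamma+\log|\nabla W|$ completes a vacuum solution. If $\gamma=0$ on the axis $W=0$, then:
\begin{enumerate}
\item[(W1)] the metric is smooth across the axis wherever $\nu$ is locally bounded;
\item[(W2)] if $(W,Z)$ covers a neighbourhood of infinity where $\nu\to0$, the metric is asymptotically flat, with ADM mass $M$ given by $\nu=-M|(W,Z)|^{-1}+O(|(W,Z)|^{-2})$;
\item[(W3)] (Geroch and Hartle \cite{GH}) if $m>0$, if $\nu-\nu_S(W,Z)$ is harmonic in a neighbourhood of $\Sigma$ and takes the same value $v_0$ at both ends of $\Sigma$, then the metric extends smoothly through a nondegenerate horizon of area $16\pi m^2e^{-2v_0}$.
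\end{enumerate}
In (W3), $\gamma$ is only required to vanish on the axis outside $\Sigma$.

\subsection{The limiting cross-section}
Let $\Gamma_2$ be the convolution with $\frac1{2\pi}\log|\cdot|$ in the plane. Let $U_1$ be the radial solution of $-\Delta U_1=h(U_1)$ with $U_1(0)=1$. The function $sU_1'(s)$ is negative and nonincreasing for $s>0$. Hence $U_1$ vanishes at some radius $s_0$, and $U_1(s)=-\mu\log(s/s_0)$ for $s\ge s_0$, with $\mu>0$.

Replacing $G$ by $s_0^2G(\mu\,\cdot)$ only changes $A$ and $w$ in \eqref{ansatz}. After this replacement, $U(y)=U_1(s_0|y|)/\mu$ satisfies
\[
-\Delta U=h(U),\qquad U(y)=-\log|y|\ \text{ for }|y|\ge1,\qquad\int_{\R^2}h(U)=2\pi,\qquad U=-\Gamma_2h(U),
\]
and $U'(s)<0$ for $s>0$.

Let $\Omega=\{|y|\le2\}$. All the functions of $y$ below are even in $y_2$. We set
\[
X=\Bigl\{\varphi\in C(\Omega):\varphi(0)=0,\ \int_\Omega\varphi y_1=0\Bigr\},\qquad
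\Pi\varphi=\varphi-\varphi(0)-y_1\frac{\int_\Omega\varphi y_1}{\int_\Omega y_1^2}.
\]
Thus $\Pi$ is a projection onto $X$ whose kernel is spanned by $1$ and $y_1$. The next lemma is a form of the known nondegeneracy of such profiles; see \cite{DY} for power nonlinearities.

\begin{lemma}\label{lemLinear}
The operator $\mathcal L\varphi=\varphi+\Pi\,\Gamma_2(h'(U)\varphi)$ is an isomorphism of $X$.
\end{lemma}

\begin{proof}
As $\mathcal L$ is a compact perturbation of the identity, we only need to prove that it is injective. If $\mathcal L\varphi=0$, then $\varphi=-\Gamma_2(h'(U)\varphi)+c_0+c_1y_1$. This formula extends $\varphi$ to a smooth solution of $-\Delta\varphi=h'(U)\varphi$ in $\R^2$.

Let $\varphi_l(s)\cos l\vartheta$ be the Fourier modes of $\varphi$ in polar coordinates. Since $\varphi_0(0)=0$, uniqueness for the radial equation gives $\varphi_0=0$. The function $Y=-U'>0$ solves the equation of the mode $l=1$ and is regular at the origin. Hence $\varphi_1$ is a multiple of $Y$, and it vanishes because $\int_\Omega\varphi y_1=0$.

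For $l\ge2$, the quotient $\psi=\varphi_l/Y$ satisfies $(sY^2\psi')'=(l^2-1)Y^2\psi/s$. It is $O(s^{l-1})$ at $0$ and is a multiple of $s^{1-l}$ for $s\ge1$. Testing with $\psi$ therefore gives
\[
\int_0^\infty\Bigl(sY^2\psi'^2+(l^2-1)\frac{Y^2\psi^2}s\Bigr)\du s=0,
\]
so that $\varphi_l=0$.
\end{proof}

\subsection{Estimates on potentials}
From now on, $m$ and $R_1,\dots,R_N$ are as in theorem~\ref{thmHole}, $\eps$ is small, and the constants do not depend on $\eps$. We write
\[
\delta=\frac1{\log\frac1\eps},\qquad K_j=x_j+\eps\Omega,\qquad K=\bigcup_jK_j,\qquad\jap x=1+|x|,
\]
\[
d(x)=\eps+\min\{1,|x-x_1|,\dots,|x-x_N|\}.
\]
For every fixed bounded set $D\subset\R^2$, one has
\begin{equation}\label{planar}
\int_K\frac{\mathrm dx'}{\eps^2|x-x'|}\le\frac C{d(x)},\quad
\int_D\frac{d(x')^{-2}}{|x-x'|}\du x'\le\frac C{\delta\,d(x)},\quad
\int_D\frac{d(x')^{-3/2}}{|x-x'|}\du x'\le\frac C{\sqrt{d(x)}}.
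\end{equation}
The first bound is immediate. For the other two, note that $d$ is $1$-Lipschitz and treat separately the region $|x-x'|<d(x)/2$, where $d(x')$ is comparable to $d(x)$. Outside that region, use $\int_Dd^{-2}\le C/\delta$ for the second bound and $|x-x'|\ge d(x')/3$ for the third.

For $k\in\{3,4\}$, let $\Delta_k=\Delta+\frac{k-2}r\partial_r$ be the Laplacian on axisymmetric functions on $\R^k$. Let $\Gamma_k$ be its inverse, given by the Newtonian potential.

\begin{lemma}\label{lemPotential}
\begin{enumerate}
\item[(a)] If $|\phi|\le\eps^{-2}\mathbf 1_K$, then $|\nabla\Gamma_k\phi|\le Cd^{-1}\jap x^{1-k}$.
\item[(b)] If $|\phi|\le d^{-2}\jap x^{-4}$, then $|\nabla\Gamma_3\phi|\le C\delta^{-1}d^{-1}\jap x^{-2}$.
\item[(c)] If $|\phi|\le d^{-3/2}\jap x^{-4}$, then $|\nabla\Gamma_3\phi|\le Cd^{-1/2}\jap x^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $\phi$ supported outside a small fixed neighbourhood of the points $x_j$ vanishes in (a). In (b) and (c) it is $O(\jap x^{-4})$, and the gradient of its potential in $\R^3$ is $O(\jap x^{-2})$.

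For $x'$ in that neighbourhood, integration over the angular variables bounds the gradient of the kernel by
\[
C\int_0^\pi\frac{\sin^{k-3}\vartheta\du\vartheta}{\bigl(|x-x'|^2+4rr'\sin^2\frac\vartheta2\bigr)^{(k-1)/2}}\le C\min\Bigl\{\frac1{|x-x'|},\frac1{|x-x'|^{k-1}}\Bigr\}.
\]
We conclude by \eqref{planar} for bounded $x$, and by the $L^1$ norm of $\phi$ for large $x$.
\end{proof}

\subsection{The fields generated by prescribed cores}
Let $I_j=[V_j^*/2,2V_j^*]$. Let $\mathcal K_\eps$ be the set of families $(V_j,\varphi_j,\xi_j)_{1\le j\le N}$ with
\[
V_j\in I_j,\qquad\varphi_j\in X,\quad\|\varphi_j\|_\infty\le\delta^{1/2},\qquad\xi_j\in C(\Omega),\quad\|\xi_j\|_\infty\le\delta^{3/4}.
\]
Given such a family, set $\kappa_j=V_j\delta$. Define $S=P=0$ outside $K$ and, at $x=x_j+\eps y\in K_j$,
\begin{equation}\label{sources}
S=\frac{r_j\kappa_j}{\eps^2}e^{\xi_j}h_{\kappa_j}(U+\varphi_j),\qquad
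P=\frac{r_j\kappa_j}{\eps^2}e^{\xi_j}(h_{\kappa_j}-h_{3\kappa_j})(U+\varphi_j).
\end{equation}
These functions are continuous and vanish for $|y|\ge3/2$. By \eqref{hk}, $0\le P\le C\delta S\le C\delta^2\eps^{-2}$. Moreover,
\begin{equation}\label{taylor}
e^{\xi_j}h_{\kappa_j}(U+\varphi_j)=h(U)+h'(U)\varphi_j+O(\delta^{3/4})=h(U)+O(\delta^{1/2}).
\end{equation}
All the estimates of this section and the next are uniform over $\mathcal K_\eps$, and $W,\nu,\zeta$ are even in $z$.

\subsubsection{The function $W$}
Set $B=1+\Gamma_4(P/r)$ and $W=rB$, so that $\Delta W=P$. Lemma~\ref{lemPotential}~(a) and an integration from infinity give
\begin{equation}\label{West}
|\nabla B|\le\frac{C\delta^2}{d\jap x^3},\qquad|B-1|\le\frac{C\delta^2}{\jap x^2}\log\frac3d\le C\delta,\qquad|\nabla W-\mathbf e_r|\le\frac{C\delta^2}d .
\end{equation}

\subsubsection{The function $\nu$}
We first define the contribution $\nu_*$ of the black hole. If $m=0$, set $\nu_*=0$. If $m>0$, note that the odd extension of $W$ is harmonic in a fixed neighbourhood of the rectangle $Q=[-\frac{r_1}2,\frac{r_1}2]\times[-m-1,m+1]$. Let $Z$ be its conjugate with $Z(0,0)=0$; it is even in $r$ and odd in $z$. The map $(W,Z)$ differs from the identity by $O(\delta^2)$ in every $C^l(Q)$. Fix a cutoff $\chi_0$, even in $r$ and $z$, supported in the interior of $Q$ and equal to $1$ near $\Sigma$, and set
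\[
\nu_*=\chi_0\,\nu_S(W,Z)+(1-\chi_0)\,\nu_S(r,z).
\]

Let $\mathcal D=W^{-1}\dive(W\nabla\,\cdot\,)=\Delta_3+B^{-1}\nabla B\cdot\nabla$. By conformal invariance, $\mathcal D\nu_*=0$ for $r>0$ in the interior of $\{\chi_0=1\}$. In the rest of $Q$, the difference $\nu_*-\nu_S$ is even in $r$ and is $O(\delta^2)$ in $C^2$. Outside $Q$, $\mathcal D\nu_*=B^{-1}\nabla B\cdot\nabla\nu_S$. Therefore
\begin{equation}\label{nustar}
|\mathcal D\nu_*|\le C\delta^2d^{-1}\jap x^{-4}.
\end{equation}

The main contribution of the $j$-th core is $\sigma_j=r_j^{-1}\Gamma_2(S\mathbf 1_{K_j})$. We compare it with
\[
\sigma_j^0(x)=\kappa_j\Bigl(\log\eps-U\Bigl(\frac{x-x_j}\eps\Bigr)\Bigr),
\]
which equals $\kappa_j\log|x-x_j|$ for $|x-x_j|\ge\eps$. Fix cutoffs $\chi_j$, even in $z$, equal to $1$ near $x_j$, with disjoint compact supports in $\{r>r_1/2\}$. By \eqref{planar} and \eqref{taylor}, on the support of $\chi_j$,
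\begin{equation}\label{sigma}
|\nabla\sigma_j^0|\le\frac{C\delta}d,\qquad|\nabla(\sigma_j-\sigma_j^0)|\le\frac{C\delta^{3/2}}d,\qquad|\sigma_j-\sigma_j^0|\le C\delta^{3/2}\log\frac3d .
\end{equation}

\begin{proposition}\label{propNu}
There is an axisymmetric function $v\in C^1(\R^3)$, tending to $0$ at infinity, such that $\nu=\nu_*+\sum_j\chi_j\sigma_j+v$ solves $\dive(W\nabla\nu)=S$ in $\R^2_+$, and
\[
|\nabla v|\le C\Bigl(\frac{\delta^2}d+\frac\delta{\sqrt d}\Bigr)\jap x^{-2},\qquad|v|\le C\delta .
\]
For fixed $\eps$, the function $v$ depends continuously in $C^1$ on the element of $\mathcal K_\eps$.
\end{proposition}

\begin{proof}
We must solve $\mathcal Dv=\phi$, where $\phi=S/W-\mathcal D(\nu_*+\sum_j\chi_j\sigma_j)$. On $K_j$ we have $W=r_j+O(\delta)$. On the support of $\chi_j$ we have $\Delta_3(\chi_j\sigma_j)=S/r_j+O(\delta/d)$. With \eqref{West}, \eqref{nustar} and \eqref{sigma}, this gives
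\[
|\phi|\le C\delta^2\eps^{-2}\mathbf 1_K+C\Bigl(\frac{\delta^3}{d^2}+\frac\delta d\Bigr)\jap x^{-4}.
\]
By lemma~\ref{lemPotential}, $\nabla\Gamma_3\phi$ satisfies the bound claimed for $\nabla v$.

Consider the Banach space of axisymmetric $C^1$ functions that are even in $z$ and vanish at infinity, with the norm $\|v\|=\sup d\jap x^2|\nabla v|$. By \eqref{West} and lemma~\ref{lemPotential}~(b), the operator $Av=\Gamma_3(B^{-1}\nabla B\cdot\nabla v)$ has norm at most $C\delta$ on this space. Set $v=(1+A)^{-1}\Gamma_3\phi$. Then $\|v\|\le C\delta$ and $\|Av\|\le C\delta^2$, and the gradient bound follows from $v=\Gamma_3\phi-Av$. The bound on $v$ follows by integration from infinity. Finally, $\Gamma_3\phi$ and $A$ depend continuously on the data in this norm.
\end{proof}

\subsubsection{The function $\zeta$}
Set $\rho=\delta^{2/3}$, and let $D_j$ be the disc of centre $x_j$ and radius $\rho$. Since $\eps=e^{-1/\delta}$, the core $K_j$ is much smaller than $D_j$. By proposition~\ref{propNu} and \eqref{sigma}, for $|x-x_j|\le2\rho$,
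\begin{equation}\label{nuLocal}
\nabla\nu=\nabla\nu_S+\nabla\sigma_j^0+O\Bigl(\frac{\delta^{3/2}}d+\frac\delta{\sqrt d}\Bigr),\qquad|\nabla\nu|\le C\Bigl(1+\frac\delta d\Bigr).
\end{equation}

In the part of $\R^2_+$ where $|x-x_j|>\rho/2$ for all $j$, we have $S=P=0$, and $\nabla W\ne0$ by \eqref{West}. Hence \eqref{gamma} defines a closed one-form there. This form is invariant under $z\mapsto-z$, a reflection which reverses the orientation of $\partial D_j$, so its periods vanish. It therefore has a primitive $\gamma$, which is even in $z$.

Away from the singular segment of $\nu_*$, we have $\nabla\gamma=O(r)$ near the axis. Thus $\gamma$ is constant on each component of the regular part of the axis. By evenness there is a single constant, which we take to be $0$. Set
\[
\zeta^\ext=\gamma+\log|\nabla W|.
\]
We define $\zeta=\zeta^\ext$ outside the discs $D_j$. In $D_j$, we let $\zeta$ be the solution of
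\begin{equation}\label{zetaIn}
\Delta\zeta=\frac{S-P}W-|\nabla\nu|^2\quad\text{in }D_j,\qquad\zeta=\zeta^\ext\quad\text{on }\partial D_j .
\end{equation}
At this stage the normal derivative of $\zeta$ may jump across $\partial D_j$.

\begin{lemma}\label{lemZeta}
One has $|\nabla\zeta^\ext|\le C$ on $\partial D_j$ and $|\nabla\zeta|\le C(1+\delta/d)$ in $\bar D_j$.
\end{lemma}

\begin{proof}
Interior estimates in the annulus $\rho/2<|x-x_j|<2\rho$, together with \eqref{West} and \eqref{nuLocal}, give on $\partial D_j$
\begin{equation}\label{circle}
|\nabla^l(W-r)|\le C\delta^2\rho^{-l}\quad(1\le l\le3),\qquad|\nabla\nu|+\rho|\nabla^2\nu|\le C .
\end{equation}
Hence $|\nabla\zeta^\ext|+\rho|\nabla^2\zeta^\ext|\le C$ on $\partial D_j$. By scaling, the harmonic extension of these boundary values has gradient $O(1)$ in $\bar D_j$.

The right-hand side of \eqref{zetaIn} is bounded by $C(\delta\eps^{-2}\mathbf 1_K+\delta^2d^{-2}+1)$, and the gradient of the Green function of a disc is bounded by $C/|x-x'|$. We conclude by \eqref{planar}.
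\end{proof}

\section{Asymptotics of the fields}\label{secAsymptotics}

\subsection{Behaviour in the cores}
To obtain a solution, we shall need $U+\varphi_j$ and $\xi_j$ to reproduce the following functions of $y\in\Omega$:
\[
\Psi_j(y)=\frac1{2\kappa_j}\log(We^{-2\nu})(x_j+\eps y),\qquad
\Xi_j(y)=\log\frac{(We^{2\zeta-6\nu})(x_j+\eps y)}{(We^{2\zeta-6\nu})(x_j)} .
\]

\begin{proposition}\label{propCore}
One has
\begin{gather}
\tag{a}\bigl\|\Pi\bigl(\Psi_j-U+\Gamma_2(h'(U)\varphi_j)\bigr)\bigr\|_{C^1(\Omega)}\le C\delta^{3/4},\\
\tag{b}\|\nabla(\Psi_j-U)\|_\infty\le C\delta^{1/2},\qquad\|\Xi_j\|_{C^1(\Omega)}\le C\delta,\\
\tag{c}W=r_j+O(\delta),\qquad\nu=\nu_S(x_j)-V_j+O(\delta^{1/2})\qquad\text{on }K_j .
\end{gather}
\end{proposition}

\begin{proof}
On $K_j$, the gradients of $\log W$, $\nu_*$ and $v$ are $O(\delta^2/\eps)$. By the definition of $\sigma_j$, it follows that
\[
\nabla\Psi_j=-\nabla\Gamma_2\bigl(e^{\xi_j}h_{\kappa_j}(U+\varphi_j)\bigr)+O(\delta)\quad\text{in }\Omega .
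\]
Since $U=-\Gamma_2h(U)$ and $\Gamma_2$ is bounded from $L^\infty(\Omega)$ to $C^1(\Omega)$, the expansion \eqref{taylor} yields (a) and the first part of (b). The second part of (b) holds because the gradients of $\log W$, $\nu$ and $\zeta$ are $O(\delta/\eps)$ on $K_j$. Finally, (c) follows from \eqref{West}, \eqref{sigma}, proposition~\ref{propNu} and the identity $\kappa_j\log\eps=-V_j$.
\end{proof}

\subsection{The radial force}
Let $n$ be the outer unit normal to $\partial D_j$, and let
\[
J=\partial_n\zeta|_{D_j}-\partial_n\zeta^\ext
\]
be the jump of the normal derivative. We define the force on the $j$-th ring by
\[
\mathcal F_j=\int_{\partial D_j}J\,\partial_rW .
\]

\begin{proposition}\label{propForce}
As $\eps\to0$, one has $\mathcal F_j=2\pi\kappa_j(V_j^*-V_j)+o(\delta)$.
\end{proposition}

\begin{proof}
By lemma~\ref{lemZeta}, $J=O(1)$. Hence, by \eqref{circle} and \eqref{zetaIn},
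\[
\mathcal F_j=\int_{\partial D_j}J+O(\delta^2)=\int_{D_j}\frac{S-P}W-\int_{D_j}|\nabla\nu|^2-\int_{\partial D_j}\partial_n\zeta^\ext+O(\delta^2).
\]
We evaluate the three integrals.

By \eqref{sources} and \eqref{taylor}, the first one is $2\pi\kappa_j+o(\delta)$.

For the second one, we have
\[
\int_{D_j}|\nabla\sigma_j^0|^2=2\pi\kappa_j^2\Bigl(\log\frac\rho\eps+O(1)\Bigr)=2\pi\kappa_jV_j+o(\delta).
\]
By \eqref{nuLocal}, $|\nabla\nu|^2-|\nabla\sigma_j^0|^2=O(\delta^{5/2}d^{-2}+\delta^2d^{-3/2}+\delta d^{-1}+1)$. The integral of this error over $D_j$ is $O(\delta^{3/2}+\delta^2\rho^{1/2}+\delta\rho+\rho^2)=o(\delta)$.

In the third integral, the term $\log|\nabla W|$ contributes $O(\delta^2/\rho)=o(\delta)$ by \eqref{circle}. By \eqref{gamma}, \eqref{West} and \eqref{nuLocal}, we have on $\partial D_j$
\[
\partial_n\gamma=r\bigl(2\,\partial_r\nu\,\partial_n\nu-|\nabla\nu|^2n_r\bigr)+O\Bigl(\frac{\delta^2}\rho\Bigr),\qquad
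\nabla\nu=\nabla\nu_S+\frac{\kappa_j}\rho n+o\Bigl(\frac\delta\rho\Bigr).
\]
Expanding the quadratic expression, we obtain
\[
\partial_n\gamma=\partial_n\gamma_S+\frac{2\kappa_j}\rho\,r\,\partial_r\nu_S+o\Bigl(\frac\delta\rho\Bigr)+O\Bigl(\frac{\delta^2}{\rho^2}\Bigr).
\]
As $\gamma_S$ is smooth near $x_j$, its flux through $\partial D_j$ is $O(\rho^2)=o(\delta)$. By \eqref{schw}, the third integral is thus $4\pi\kappa_jm/(R_j-m)+o(\delta)$.

Altogether,
\[
\mathcal F_j=2\pi\kappa_j\Bigl(1-V_j-\frac{2m}{R_j-m}\Bigr)+o(\delta),
\]
which is the claim.
\end{proof}

The three terms in the last formula are the centrifugal force of the light, the attraction of the ring on itself, and the attraction of the black hole.

\section{Construction and asymptotics of geons}\label{secGeons}

\subsection{Selection of the cores}

\begin{proposition}\label{propFixed}
For every small $\eps$, there is an element of $\mathcal K_\eps$ such that, for every $j$,
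\[
\Pi(U+\varphi_j-\Psi_j)=0,\qquad\xi_j=\Xi_j,\qquad\mathcal F_j=0 .
\]
Moreover, $V_j\to V_j^*$ as $\eps\to0$.
\end{proposition}

\begin{proof}
Define a map on $\mathcal K_\eps$ by
\[
\varphi_j'=\mathcal L^{-1}\Pi\bigl(\Psi_j-U+\Gamma_2(h'(U)\varphi_j)\bigr),\qquad\xi_j'=\Xi_j,
\]
and by letting $V_j'$ be the point of $I_j$ nearest to $V_j+\mathcal F_j/\delta$. By lemma~\ref{lemLinear} and proposition~\ref{propCore}, $\|\varphi_j'\|_\infty\le C\delta^{3/4}$ and $\|\xi_j'\|_\infty\le C\delta$. Hence the map sends the closed convex set $\mathcal K_\eps$ into itself. The $C^1$ bounds of proposition~\ref{propCore} show that its image is relatively compact in $(\R\times X\times C(\Omega))^N$.

The map is continuous. Indeed, for fixed $\eps$, the sources depend continuously on the data in the uniform norm. So do $W$ and $\nu$ in $C^1$ near $\bar D_j$ and, by interior estimates, in every $C^l$ near $\partial D_j$. Up to an additive constant, which affects neither $\Xi_j$ nor $\mathcal F_j$, the solution of \eqref{zetaIn} then depends continuously on the data in $C^1(\bar D_j)$.

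Schauder's theorem provides a fixed point. At this point, $\xi_j=\Xi_j$ and, by the definition of $\mathcal L$, $\varphi_j=\Pi(\Psi_j-U)$. If $\mathcal F_j>0$, then $V_j'=V_j$ forces $V_j=2V_j^*$, where $\mathcal F_j<0$ by proposition~\ref{propForce}. In the same way, $\mathcal F_j<0$ forces $V_j=V_j^*/2$, where $\mathcal F_j>0$. Therefore $\mathcal F_j=0$, and proposition~\ref{propForce} gives $V_j\to V_j^*$.
\end{proof}

\subsection{The remaining Einstein equations}

\begin{proposition}\label{propEinstein}
For the element given by proposition~\ref{propFixed}, the functions $W,\nu,\zeta$ are smooth in $\R^2_+$ and satisfy \eqref{P} and $\Phi=0$. On each $K_j$, the relations \eqref{uDef} and \eqref{SP} hold with $\kappa=\kappa_j$, $u(x_j+\eps y)=(U+\varphi_j)(y)$ and some constants $a_j,b_j>0$.
\end{proposition}

\begin{proof}
Since $\xi_j=\Xi_j$, the definition \eqref{sources} takes the form \eqref{SP} with a constant $a_j>0$. Since $\Pi(U+\varphi_j-\Psi_j)=0$, there are constants $c_j$ and $\lambda_j$ such that
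\begin{equation}\label{multiplier}
\log W-2\nu-2\kappa_ju=c_j+\lambda_jr\quad\text{on }K_j .
\end{equation}
Thus $S$ and $P$ are smooth functions of $(r,W,\nu,\zeta)$ on $K_j$, and they vanish near $\partial K_j$. By elliptic regularity applied to \eqref{P}, the functions $W$, $\nu$ and $\zeta$ are smooth in $\bar D_j$.

By lemma~\ref{lemBianchi}, used with $a=0$ outside $K_j$, we have
\begin{equation}\label{dbar}
\bar\partial\Phi=\lambda_j\bigl(S-\tfrac32P\bigr)\quad\text{in }D_j .
\end{equation}
The expression $\Phi$ vanishes when $\zeta$ is replaced by $\zeta^\ext$, and $\zeta-\zeta^\ext=0$ on $\partial D_j$. Hence
\begin{equation}\label{boundary}
(n_r+in_z)\,\Phi=(n_r+in_z)\,\partial W\,\partial(\zeta-\zeta^\ext)=J\,\partial W\quad\text{on }\partial D_j .
\end{equation}
Integrating \eqref{dbar} over $D_j$ and taking real parts, we find
\[
\lambda_j\int_{D_j}\bigl(S-\tfrac32P\bigr)=\mathcal F_j=0 .
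\]
The integral is positive because $P\le C\delta S$. Therefore $\lambda_j=0$. Then \eqref{multiplier} becomes \eqref{uDef}, and $\Phi$ is holomorphic in $D_j$.

By \eqref{circle}, $\partial W$ is close to $1$ on $\partial D_j$, so it has a smooth argument there. Let $H$ be holomorphic in $D_j$ and continuous on $\bar D_j$, with $\operatorname{Im}H=\arg\partial W$ on $\partial D_j$. By \eqref{boundary}, the holomorphic function
\[
(r+iz-r_j)\,e^{-H}\,\Phi
\]
is real on $\partial D_j$, and is therefore constant. It vanishes at $x_j$, so $\Phi=0$ in $D_j$.

By \eqref{boundary} again, $J=0$. Thus $\zeta$ is of class $C^1$ across $\partial D_j$ and solves the third equation of \eqref{P} on both sides, so it is smooth. Outside the discs, all the equations hold by the construction of $\zeta^\ext$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of theorem~\ref{thmHole}]
Take the fields of proposition~\ref{propEinstein}. Over the solid torus generated by $K_j$, define $f$ by \eqref{ansatz} with $w=2\kappa_j$, $b=b_j$ and the amplitude $A$ corresponding to $a_j$. Set $f=0$ elsewhere. Since $u<0$ near $\partial K_j$, the density vanishes there. It is thus smooth and constant along null geodesics, and $(g,f)$ solves \eqref{EV} for $r>0$.

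On $K_j$, the set $\{T\ne0\}$ is $\{u>0\}$. By \eqref{uDef}, $\nabla(U+\varphi_j)=\nabla\Psi_j$, so proposition~\ref{propCore}~(b) shows that $\varphi_j\to0$ in $C^1(\Omega)$. As $U$ vanishes exactly on the unit circle, where $\nabla U\ne0$, the ring is $\eps$-thin at $x_j$.

Near the axis and near infinity the metric is a Weyl metric, with $\gamma=0$ on the regular part of the axis. There $W=rB$ with $B$ smooth, so $(W,\theta,Z)$ are smooth local cylindrical coordinates. By (W1), the metric is smooth across the regular part of the axis.

Outside a large disc, the odd extension of $W$ is harmonic and equals $r+O(1/|x|)$. It has therefore a single-valued conjugate $z+O(1/|x|)$, and (W2) applies.

If $m>0$, then $\nu=\nu_S(W,Z)+v$ near the singular segment. The function $v$ is bounded and is harmonic in Weyl coordinates off the axis, hence also across it. It is even in $Z$ and is $O(\delta)$. Thus (W3) gives the horizon and the limit of its area.

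Away from the points $x_j$, the convergence of $W$ and $\nu$ follows from \eqref{West}, \eqref{sigma}, proposition~\ref{propNu} and interior estimates. That of $\zeta$ follows by integrating \eqref{gamma} from the point $(0,m+2)$.

The limits of $e^\nu$ and $We^{-\nu}$ on the rings follow from proposition~\ref{propCore}~(c), from $V_j\to V_j^*$ and from \eqref{schw}. In a fixed neighbourhood of $x_j$, outside $D_j$, both $\nabla\gamma$ and $\log|\nabla W|$ are bounded. Hence $\zeta=O(1)$ on $\partial D_j$, and lemma~\ref{lemZeta} gives $\zeta=O(1)$ in $D_j$.

Finally, we integrate $\dive(W\nabla\nu)=S$ over $\R^2_+$. The flux of $W\nabla\nu$ through a curve is conformally invariant, so it can be computed in Weyl coordinates. It equals $2M_\eps$ at infinity and $2m$ around the singular segment. By \eqref{sources} and \eqref{taylor},
\[
M_\eps-m=\frac12\int_{\R^2_+}S=\pi\delta\sum_{j=1}^Nr_jV_j+o(\delta).\qedhere
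\]
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmGeon}]
Apply theorem~\ref{thmHole} with $m=0$ and $N=1$, so that $r_1=R$ and $V_1^*=1$. It remains to check completeness. For fixed $\eps$, the function $\nu$ is bounded and the spatial metric is uniformly equivalent to the Euclidean one. Along any geodesic, $e^{2\nu}\dot t$ and $g(\dot\gamma,\dot\gamma)$ are constant, so $\dot t$ and the spatial velocity are bounded. The geodesic is therefore defined for all values of its parameter.
\end{proof}

\subsection{Comparison with spherical shells}
We close with the elementary bound quoted in the introduction.

\begin{proposition}\label{propSphere}
Consider a smooth static spherically symmetric solution of \eqref{EV} with ADM mass $M$, whose matter is nontrivial and is supported in $R_1\le R\le R_2$. If it coincides for $R<R_1$ with the Schwarzschild metric of mass $m$, where $0\le2m<R_1$, then $M-m\ge(R_1-3m)/4$.
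\end{proposition}

\begin{proof}
Write the metric as $-e^{2\nu}\mathrm dt^2+(1-2\mathfrak m/R)^{-1}\mathrm dR^2+R^2g_{S^2}$. Let $\varrho$ be the energy density and $\varpi$ the radial pressure. Since $T$ is trace-free, the field equations give
\[
\mathfrak m'=4\pi R^2\varrho,\qquad R\nu'=\frac{\mathfrak m+4\pi R^3\varpi}{R-2\mathfrak m},\qquad\varpi'=-(\varrho+\varpi)\nu'+\frac{\varrho-3\varpi}R .
\]
Hence $(R^3\varpi)'\le R^2\varrho$, so that $4\pi R^3\varpi\le\mathfrak m-m$. Moreover,
\[
(R^2e^{2\nu}\varpi)'=Re^{2\nu}(\varrho-\varpi)(1-R\nu').
\]
The left-hand side has zero integral, and $\varrho>\varpi$ wherever $\varrho>0$. Thus $R\nu'\ge1$ at some point of the support. At that point, $R_1\le R\le3\mathfrak m+4\pi R^3\varpi\le4M-m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} E. Ames and H. Andr\'easson, \emph{Stationary solutions of the axially symmetric Einstein--Vlasov system: present status and open problems}, arXiv:2310.00776.

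\bibitem{AAL} E. Ames, H. Andr\'easson and A. Logg, \emph{Cosmic string and black hole limits of toroidal Vlasov bodies in general relativity}, Phys. Rev. D \textbf{99} (2019), 024012.

\bibitem{An} H. Andr\'easson, \emph{Existence of steady states of the massless Einstein--Vlasov system surrounding a Schwarzschild black hole}, Ann. Henri Poincar\'e \textbf{22} (2021), 4271--4297.

\bibitem{AFT} H. Andr\'easson, D. Fajman and M. Thaller, \emph{Models for self-gravitating photon shells and geons}, Ann. Henri Poincar\'e \textbf{18} (2017), 681--705.

\bibitem{AKR1} H. Andr\'easson, M. Kunze and G. Rein, \emph{Existence of axially symmetric static solutions of the Einstein--Vlasov system}, Comm. Math. Phys. \textbf{308} (2011), 23--47.

\bibitem{AKR2} H. Andr\'easson, M. Kunze and G. Rein, \emph{Rotating, stationary, axially symmetric spacetimes with collisionless matter}, Comm. Math. Phys. \textbf{329} (2014), 787--808.

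\bibitem{DY} E. N. Dancer and S. Yan, \emph{The Lazer--McKenna conjecture and a free boundary problem in two dimensions}, J. London Math. Soc. \textbf{78} (2008), 639--662.

\bibitem{dVVS} S. de Valeriola and J. Van Schaftingen, \emph{Desingularization of vortex rings and shallow water vortices by a semilinear elliptic problem}, Arch. Ration. Mech. Anal. \textbf{210} (2013), 409--450.

\bibitem{Er} F. J. Ernst, \emph{Linear and toroidal geons}, Phys. Rev. \textbf{105} (1957), 1665--1670.

\bibitem{GH} R. Geroch and J. B. Hartle, \emph{Distorted black holes}, J. Math. Phys. \textbf{23} (1982), 680--692.

\bibitem{Ja} F. E. Jabiri, \emph{Stationary axisymmetric Einstein--Vlasov bifurcations of the Kerr spacetime}, preprint (2022).

\bibitem{Lambda} \emph{Self-gravitating photon shells with a non-vanishing cosmological constant}, arXiv:2612.13982.

\bibitem{SVS} D. Smets and J. Van Schaftingen, \emph{Desingularization of vortices for the Euler equation}, Arch. Ration. Mech. Anal. \textbf{198} (2010), 869--925.

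\bibitem{Ta} M. Taylor, \emph{The global nonlinear stability of Minkowski space for the massless Einstein--Vlasov system}, Ann. PDE \textbf{3} (2017), Art. 9.

\bibitem{TEP} R. C. Tolman, P. Ehrenfest and B. Podolsky, \emph{On the gravitational field produced by light}, Phys. Rev. \textbf{37} (1931), 602--615.

\bibitem{We} H. Weyl, \emph{Zur Gravitationstheorie}, Ann. Physik \textbf{54} (1917), 117--145.

\bibitem{Wh} J. A. Wheeler, \emph{Geons}, Phys. Rev. \textbf{97} (1955), 511--536.

\end{thebibliography}

\end{document}
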